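\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\sV}{{\mathsf V}}
\newcommand{\Lb}{{\overline\Lambda}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Sol}{\operatorname{Sol}}
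\newcommand{\RHL}{\Rep_{\rm HL}(V_{\g_k})}

\begin{document}

\title[Fusion graphs and the Kazhdan--Lusztig--Finkelberg theorem]
{Fusion graphs and specialization in the Kazhdan--Lusztig--Finkelberg theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that, for every complex simple Lie algebra $\g$ and every
positive integer level $k$, the Huang--Lepowsky category of the affine vertex
operator algebra $V_{\g_k}$ is ribbon equivalent to the quantum group fusion
category $\cC(\g,q,\ell)$. This is the main theorem of Ciamprone, Giannone and
Pinzari, without their restriction to the classical types and $G_2$. The proof
uses neither the Kazhdan--Lusztig category, nor the Verlinde formula, nor
Schur--Weyl duality. It rests on two observations. A semisimple braided tensor
category is determined by the action of one braiding on the paths of length two
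in its fusion graph. A family of such actions that has a unitary specialization
has no other specialization at the same point. We deduce that the Zhu algebra is
a unitary coboundary weak quasi-Hopf algebra and a twist of a weak Hopf algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical context}
Let $\g$ be a complex simple Lie algebra. Drinfeld \cite{D1,D2} proved that the
braided tensor category defined by the Knizhnik--Zamolodchikov (KZ) equations is
equivalent to that of the quantum group when the deformation parameter is
formal. Kazhdan and Lusztig \cite{KL} reached roots of unity by constructing a
nonsemisimple tensor category of modules over the affine Lie algebra at negative
level. Finkelberg \cite{F} passed from there to positive integer levels. His
argument needs the Verlinde formula and leaves out some low levels, among them
$E_8$ at level $2$; see \cite{H2}.

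Huang and Lepowsky \cite{HL} constructed a braided tensor category $\RHL$
directly at positive integer level $k$. Huang \cite{H1} proved it rigid and
modular, again through the Verlinde formula.

Ciamprone, Giannone and Pinzari \cite{CGP} compare $\RHL$ with the quantum group
fusion category by means of weak quasi-Hopf algebras. They first compare
associativity morphisms in which two of the three variables are a fundamental
representation $V$. They then apply a uniqueness theorem, proved in \cite{P},
which requires the braid group to generate the centralizer algebras of $V$. The
outcome is an equivalence in types $A,B,C,D,G_2$ and a partial comparison in the
remaining types \cite[Theorem 2.11]{CGP}.

Recent work treats admissible levels, which we do not consider. Type $A$ is
handled by Kazhdan--Wenzl theory in \cite{CGY,LW1}. Liu and Wang \cite{LW2} prove
the equivalence for all simply laced $\g$, starting from the Kazhdan--Lusztig
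equivalence at negative level. For the other types they assume that equivalence,
and announce a proof of it.

\subsection{Overview of our approach}
Choose a small generating object $V$. The spaces
$\Hom(V_\mu,V\otimes V_\lambda)$ are the edges of the fusion graph, and the
braiding of $V$ with itself acts on paths of length two. We call this datum the
\emph{connection} of the category. It determines the category, whether or not
braids generate the centralizer algebras.

Now let the level vary in a complex neighbourhood of $k$. Drinfeld's theorem
gives one generic category, with two natural lattices in it. One comes from
Lusztig's integral form, the other from the solutions of a KZ equation that are
holomorphic in the level. After we discard the paths that leave the Weyl alcove,
the two lattices reduce to the connections of the two categories to be compared.
Their relative position is a filtration preserved by the braiding. Unitarity of
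the quantum group category turns the filtration into a grading, and Ocneanu
rigidity shows that the grading is trivial. So the two reductions agree. Only
$E_8$ needs a further step, because there some edges inside the alcove must be
discarded too.

Several ideas are borrowed. The choice of $V$ goes back to Wenzl \cite{W}, and
the attention to triples $(V,V,V_\lambda)$ comes from \cite{CGP}.
Theorem~\ref{reconstruction} is a braided form of Ocneanu's reconstruction from
flat connections \cite{O,EK}. The passage from a filtration to a grading is
familiar from Kempf--Ness theory \cite{KN}. Pairing the KZ equation with its
adjoint is Finkelberg's idea. Liu and Wang \cite{LW2} also evaluate that pairing
through exponents, and study the vacuum channel as a limit from generic levels.
The estimate \eqref{casimir} is the usual Casimir argument for the simplicity of
Weyl modules at negative level; we apply it directly to a differential equation.
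What we add is Theorem~\ref{specialization} and its use in place of the
Kazhdan--Lusztig equivalence, together with the treatment of $E_8$.

\subsection{The problem under consideration}
Theorem~\ref{main} answers the following question of Huang
\cite[Problem 4.4]{H2}.

\begin{problem}
Construct the equivalence at every positive integer level, $E_8$ at level $2$
included, without passing through the Kazhdan--Lusztig equivalence.
\end{problem}

\section{Main results}

\subsection{Lie algebra and level}
Normalize the invariant form by $(\theta,\theta)=2$, where $\theta$ is the
highest root. Let $\Omega\in\g\otimes\g$ be the corresponding Casimir tensor and
$\Sigma$ the flip. Let $h^\vee$ be the dual Coxeter number and $d\in\{1,2,3\}$
the lacing number. Fix an integer $k\ge1$ and put
\[
\kappa=k+h^\vee,\qquad \ell=d\kappa,\qquad q=e^{\pi i/\ell}.
\]
For a weight $\lambda$ write
\[
\lev\lambda=(\lambda,\theta),\qquad C_\lambda=(\lambda,\lambda+2\rho),\qquad
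h_\lambda=C_\lambda/2\kappa .
\]
Let $\Lambda$ and $\Lb$ be the sets of dominant integral weights of level at most
$k$ and at most $k+1$, respectively.

The simple $\g$-module of highest weight $\lambda$, and its quantum analogues,
are denoted by $V_\lambda$. The simple objects of $\RHL$ are the modules
$L_\lambda$, $\lambda\in\Lambda$, with top level $V_\lambda$. The category
$\cC(\g,q,\ell)$ is the quotient of the category of tilting modules of $U_q(\g)$
by the negligible morphisms. Its braiding acts on a product of highest weight
vectors by the flip times $e^{\pi i(\lambda,\mu)/\kappa}$.

\subsection{The equivalence}

\begin{thm}\label{main}
For every $\g$ and every $k\geq1$ there is a ribbon braided tensor equivalence
\[
\RHL\longrightarrow\cC(\g,q,\ell),\qquad L_\lambda\longmapsto V_\lambda .
\]
In particular $\RHL$ is rigid, and it admits the structure of a unitary modular
tensor category.
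\end{thm}

\subsection{The Zhu algebra}
The Zhu algebra of $V_{\g_k}$ is $A=\bigoplus_{\lambda\in\Lambda}\End(V_\lambda)$,
and the top level functor $Z$ is a linear equivalence from $V_{\g_k}$-modules to
$A$-modules \cite{FZ,Z}. Let $\Rep_{\rm HL}(A)$ carry the transported
Huang--Lepowsky structure. Let $A_W$ be the weak Hopf algebra of the forgetful
functor $W$ of $\cC(\g,q,\ell)$. The terminology of \cite{CGP} used in the next
statement is recalled in Section~\ref{zhu-section}.

\begin{thm}\label{zhu}
For every $\g$ and every $k\ge1$ the following hold.
\begin{itemize}
\item[(a)] $\Rep_{\rm HL}(A)$ is a rigid ribbon category, and
$Z:\RHL\to\Rep_{\rm HL}(A)$ is a ribbon equivalence.
\item[(b)] With the involution defined by the compact real form of $\g$, the
algebra $A$ is a compatible unitary coboundary weak quasi-Hopf $C^*$-algebra,
isomorphic to a twist of $A_W$. Its structure maps satisfy $G=F^*$ on all pairs
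of objects, and it defines the same tensor product bifunctor as
$\Rep_{\rm HL}(A)$.
\item[(c)] Let $T$ be any twist of $A_W$. Identify $(A_W)_T$ with $A$ by any
isomorphism preserving highest weights, and let $\Rep_T(A)$ be the resulting
ribbon category. Then $Z$ has a tensor structure for which
\[
\RHL\xrightarrow{\ Z\ }\Rep_T(A)\longrightarrow\Rep(A_W)\longrightarrow\cC(\g,q,\ell)
\]
are ribbon braided tensor equivalences.
\end{itemize}
\end{thm}

This is the form in which the equivalence is stated in
\cite[Theorem 2.11]{CGP}. Part (c) applies to the twist used there and identifies
all braiding and associativity morphisms, in all types. The two bifunctors are
identified by the tensor structure that our proof supplies. We do not claim that
this identification, or the twist in (b), coincides with the particular one
written down in \cite{CGP}.

\section{Outline of the paper}

Section~\ref{abstract} proves the two uniqueness theorems.
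Section~\ref{generic} introduces the generic category and lists the properties
required of a lattice in it. They are verified for the quantum group in
Section~\ref{quantum} and for the vertex operator algebra in Section~\ref{kz}.
Sections~\ref{proof} and~\ref{zhu-section} prove Theorems~\ref{main}
and~\ref{zhu}.

The external results are stated where they are used. For Theorem~\ref{main} they
are Ocneanu rigidity, the existence and uniqueness of Drinfeld's twist at generic
parameter, and the standard construction of each of the two categories, including
unitarity on the quantum group side. No result of \cite{CGP} or \cite{P} is used.

\section{Two uniqueness results for braided tensor structures}\label{abstract}

Throughout the paper $\cO$ is the ring of germs of holomorphic functions of
$\hbar$ at $\hbar_0=1/\kappa$. It is a discrete valuation ring with uniformizer
$t=\hbar-\hbar_0$. Its field of fractions is $K$. A \emph{lattice} in a finite
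dimensional $K$-space is the $\cO$-span of a basis.

\subsection{Connections}
Fix a set of labels containing $0$, and a finite subset $\Xi$ of labels called
\emph{colours}.

\begin{defn}
A \emph{connection} over a commutative ring consists of finite free $\Xi$-graded
modules $E(\lambda,\mu)$ of \emph{edges}, and of endomorphisms $b$ of the modules
of \emph{paths}
\[
E^2(\lambda,\mu)=\bigoplus_\eta E(\lambda,\eta)\otimes E(\eta,\mu)
\]
that take paths with colours $(\omega,\omega')$ to paths with colours
$(\omega',\omega)$. The summand indexed by $\eta$ is the \emph{channel} $\eta$.
An isomorphism of connections is a family of graded isomorphisms of the edge
modules that intertwines the operators $b$.
\end{defn}

Let $\cA$ be a semisimple braided tensor category, not assumed rigid, with simple
objects $X_\lambda$ and unit $X_0$. Put $V=\bigoplus_{\omega\in\Xi}X_\omega$ and
\[
E_\cA(\lambda,\mu)=\Hom(X_\mu,V\otimes X_\lambda).
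\]
The map $u\otimes v\mapsto(1_V\otimes u)v$ identifies $E^2_\cA(\lambda,\mu)$ with
$\Hom(X_\mu,V\otimes V\otimes X_\lambda)$. Composition with $c_{V,V}\otimes1$
defines $b_\cA$, and this is the connection of $\cA$. We say that $V$
\emph{generates} $\cA$ if every simple object occurs in some tensor power $V^n$.
Equivalently, every label is reached from $0$ along nonzero edges.

\subsection{The connection determines the category}

\begin{thm}\label{reconstruction}
Let $\cA$ and $\cB$ be complex semisimple braided tensor categories with the same
labels and isomorphic connections. If $V$ generates $\cA$, then there is a
braided tensor equivalence $\cA\to\cB$ preserving the labels.
\end{thm}

\begin{proof}
We may assume the categories strict. Let $\sV$ be the functor $V\otimes-$. A
natural transformation $\sV^m\to\sV^n$ is a family of linear maps from paths of
length $m$ to paths of length $n$ with the same endpoints. Vertical and
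horizontal composition become composition and concatenation of such maps. The
transformation $c_{V,V}\otimes-$ corresponds to $b$, and $c_{V,V^n}\otimes-$ to a
product of copies of $b$ acting on consecutive edges.

Call $\xi:\sV^m\to\sV^n$ \emph{flat} if, for all objects $X$,
\begin{equation}\label{flat}
(c_{V,V^n}\otimes1_X)(1_V\otimes\xi_X)=\xi_{V\otimes X}(c_{V,V^m}\otimes1_X).
\end{equation}
By the previous paragraph, flatness is expressed in terms of the connection
alone. If $f\in\Hom(V^m,V^n)$, then $f\otimes-$ is flat by naturality of the
braiding. Conversely, \eqref{flat} determines $\xi_{V\otimes X}$ from $\xi_X$.
Since $V$ generates, a flat transformation is determined by its value on the
unit. Hence
\begin{equation}\label{flat-hom}
f\mapsto f\otimes-\ \text{ is a bijection from $\Hom(V^m,V^n)$ onto the flat
transformations.}
\end{equation}
This bijection takes composition to vertical composition, tensor products to
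horizontal composition, and $c_{V,V}$ to $b$.

The same applies to $\cB$, which has the same fusion graph. An isomorphism of
connections therefore gives an isomorphism of the full braided tensor
subcategories on the powers of $V$. It extends to direct sums and summands, that
is, to an equivalence $\cA\to\cB$. The action of $f$ on $\Hom(X_\mu,V^m)$ is the
component of $f\otimes-$ on paths from $0$ to $\mu$. So the equivalence
intertwines the functors $\Hom(X_\mu,-)$, and preserves the labels.
\end{proof}

\subsection{A unitary specialization is the only one}
We use Ocneanu rigidity in the following form \cite[Theorem 2.27]{ENO}. In a
complex fusion category, let $j_{X,Y}\in\End(X\otimes Y)$ be natural in both
variables and satisfy
\begin{equation}\label{cocycle}
j_{X\otimes Y,Z}+j_{X,Y}\otimes1=j_{X,Y\otimes Z}+1\otimes j_{Y,Z}.
\end{equation}
Then $j_{X,Y}=f_{X\otimes Y}-f_X\otimes1-1\otimes f_Y$ for some natural
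endomorphism $f$ of the identity functor.

\begin{thm}\label{specialization}
Let $(\E,b)$ be a connection over $K$. Let $E$ and $E'$ be two families of graded
lattices in the spaces $\E(\lambda,\mu)$ such that $b$ preserves both $E^2$ and
$E'^2$. Suppose that $E/tE$ is the connection of a unitary braided fusion
category $\cA$ generated by $V$. Then the connections $E'/tE'$ and $E/tE$ are
isomorphic.
\end{thm}

\begin{proof}
For each pair of labels and each colour, choose a basis $(e_i)$ of $E$ and
integers $y_1\le y_2\le\cdots$ such that $(t^{y_i}e_i)$ is a basis of $E'$. This
property survives if we replace each $e_i$ by a complex linear combination of
$e_1,\dots,e_i$ in which $e_i$ has nonzero coefficient. By Gram--Schmidt we may
thus assume that the $e_i$ reduce to orthonormal edges of $\cA$.

For a path $p=e_i\otimes e_j$ put $Y(p)=y_i+y_j$. Let $b_{rp}\in\cO$ be the
matrix of $b$ in the basis of $E^2$. Its matrix in the basis of $E'^2$ is
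\begin{equation}\label{rescale}
b'_{rp}=t^{Y(p)-Y(r)}\,b_{rp}\in\cO .
\end{equation}
Thus $b_{rp}(\hbar_0)=0$ whenever $Y(r)>Y(p)$. A unitary block triangular matrix
is block diagonal, so $b_\cA$ commutes with the diagonal operator $Y$.

Let $y$ be the natural endomorphism of $\sV$ that multiplies the edge $e_i$ by
$y_i$. Let $y^{(n)}$ be the endomorphism of $\sV^n$ that adds up $y$ along a
path. We have just shown that $e^{sy}$ is an automorphism of the connection of
$\cA$ for every $s\in\C$. Conjugation by it preserves flatness. Differentiating
at $s=0$, we find that $y^{(n)}(f\otimes-)-(f\otimes-)y^{(m)}$ is flat for every
$f\in\Hom(V^m,V^n)$. By \eqref{flat-hom} it is of the form $f'\otimes-$. This
says exactly that
\[
j_{V^n,X}:=y^{(n)}_X-y^{(n)}_{X_0}\otimes1_X
\]
is natural in the variable $V^n$, as well as in $X$. So $j$ extends to all pairs
of objects. It satisfies \eqref{cocycle}, because
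$y^{(m+n)}_X=y^{(m)}_{V^n\otimes X}+1\otimes y^{(n)}_X$. Ocneanu rigidity now
gives
\[
y_X=f_{V\otimes X}-1_V\otimes f_X+a\otimes1_X,\qquad a=y_{X_0}-f_V\in\End(V).
\]
In other words, $y_i=f_\mu-f_\lambda+a_\omega$ for every basis edge $e_i$ of
colour $\omega$ from $\lambda$ to $\mu$.

Hence $Y(p)$ depends only on the endpoints of $p$ and on its unordered pair of
colours. The operator $b$ preserves these data, so $b_{rp}\ne0$ implies
$Y(r)=Y(p)$. By \eqref{rescale}, $b'_{rp}=b_{rp}$ for all $r$ and $p$.
\end{proof}

\section{The generic category and its integral models}\label{generic}

\subsection{Drinfeld's theorem with meromorphic coefficients}
For $H=\Hom_\g(V_\nu,V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3})$
consider the equation
\begin{equation}\label{adjoint}
s'(x)=-\hbar\Big(\frac{\Omega_{12}}{x}+\frac{\Omega_{23}}{x-1}\Big)s(x),
\qquad 0<x<1,\quad s(x)\in H.
\end{equation}
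For irrational $\hbar$ it has unique fundamental solutions
\[
\Psi_0(x)=(1+O(x))\,x^{-\hbar\Omega_{12}},\qquad
\Psi_1(x)=(1+O(1-x))\,(1-x)^{-\hbar\Omega_{23}},
\]
whose first factors are holomorphic at $0$ and at $1$. They are meromorphic in
$\hbar\in\C$ and regular at $\hbar=0$; see \cite{NT1}. Let $\cG$ be the category
of finite dimensional $\g$-modules over $K$, with associator $\Psi_1^{-1}\Psi_0$
and braiding $c=\Sigma e^{\pi i\hbar\Omega}$. Put
$\mathbf q=e^{\pi i\hbar/d}$, so that $\mathbf q(\hbar_0)=q$.

We use two theorems on the generic quantum group.
\begin{itemize}
\item[(G1)] Over $\C[[\hbar]]$, the associator of \eqref{adjoint} with $+\hbar$
in place of $-\hbar$, together with the braiding $c$, defines a braided tensor
category equivalent to $\Rep U_{\mathbf q}(\g)$. The equivalence preserves
highest weights \cite{D1,D2}.
\item[(G2)] If the parameter is a complex number that is not a root of unity,
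every braided tensor structure on the identity functor of the representation
category of the quantum group is a coboundary. That is, it acts on
$\Hom(V_\nu,V_\lambda\otimes V_\mu)$ by $f_\lambda f_\mu/f_\nu$ for some nonzero
scalars $f_\lambda$ \cite[Theorem 2.1]{NT2}.
\end{itemize}
The sign in (G1) is immaterial. Apply (G1) at $-\hbar$ and reverse the braiding.
On the quantum side this gives $\Rep U_{\mathbf q}(\g)$ again, since
$U_{\mathbf q^{-1}}(\g)$ is the co-opposite of $U_{\mathbf q}(\g)$.

\begin{prop}\label{meromorphic}
There is a $K$-linear braided tensor equivalence between $\cG$ and
$\Rep U_{\mathbf q}(\g)$ that preserves highest weights.
\end{prop}

\begin{proof}
Let $M\subset\C((\hbar))$ be the field of meromorphic functions on $\C$, and let
$N$ be an algebraic closure of $\C((\hbar))$. Both categories are defined over
$M$. Choose bases over $M$ of their multiplicity spaces. For the components
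$V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$ use products of highest weight
vectors. An equivalence preserving highest weights is then a family of invertible
matrices $J_{\lambda\mu}^\nu$ satisfying polynomial equations with coefficients
in $M$.

By (G1) there is a solution over $N$. As an abstract field $N$ is isomorphic to
$\C$, and $\mathbf q$ is transcendental. So by (G2) the solution is unique up to
the factors $f_\lambda f_\mu/f_\nu$.

We remove this ambiguity as in \cite[Section 2]{NT2}. The scalars
$J_{\lambda\mu}^{\lambda+\mu}$ form a symmetric $2$-cocycle on the free
commutative monoid of dominant weights. Such a cocycle is a coboundary, so we may
make them all equal to $1$. The remaining freedom is a character $f$ of the
weight lattice, which multiplies $J_{\lambda\mu}^\nu$ by $f(\lambda+\mu-\nu)$.
Use it to make the scalars $J_{\omega_i\omega_i}^{2\omega_i-\alpha_i}$ equal to
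$1$, where $\omega_i$ and $\alpha_i$ are the fundamental weights and simple
roots. This fixes $f$ on the root lattice.

The normalized solution is therefore unique, and so it is fixed by every
automorphism of $N$ over $M$. Its entries lie in $M$, which embeds in $K$.
\end{proof}

From now on we identify the two categories.

\subsection{The generating object}
For $E_8$ at level $1$ both categories in Theorem~\ref{main} are the category of
vector spaces, so we assume $k\ge2$ when $\g=E_8$. Let $\Xi=\{\theta\}$ for
$E_8$. For all other types let $\Xi$ be the set of dominant weights of level one.
Put $V=\bigoplus_{\omega\in\Xi}V_\omega$, and let $(\E,b)$ be the connection of
$\cG$. Call $\lambda$ \emph{critical} if $\g=E_8$ and $\lev\lambda=k$.

\begin{lemma}\label{graph}
\begin{itemize}
\item[(a)] For $\lambda,\mu\in\Lambda$, every channel of $\E^2(\lambda,\mu)$ lies
in $\Lb$, with one exception. If $\lambda=\mu$ is critical, there is also the
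one-dimensional channel $\lambda+\theta$.
\item[(b)] Every $\lambda\in\Lambda$ is reached from $0$ along nonzero edges
joining distinct elements of $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Along an edge the label changes by a weight of $V$. All these weights have
level $0$ or $\pm1$, except $\pm\theta$ for $E_8$, which have level $\pm2$.

(b) If $\beta$ is an extreme weight of a summand of $V$, and $\lambda$ and
$\lambda+\beta$ are dominant, then $V_{\lambda+\beta}$ occurs in
$V\otimes V_\lambda$. In Bourbaki's numbering, each fundamental weight is a
colour or belongs to one of the following chains:
\begin{align*}
&B_n:\ \omega_1,\dots,\omega_{n-1};\qquad D_n:\ \omega_1,\dots,\omega_{n-2};
\qquad G_2:\ \omega_1,\omega_2;\\
&F_4:\ \omega_4,\omega_1\ \text{ and }\ \omega_4,\omega_3,\omega_2;\qquad
E_n:\ \omega_n,\omega_{n-1},\dots,\omega_4\ \text{ and }\
\omega_n,\omega_1,\omega_2,\omega_3 .
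\end{align*}
Each chain starts with a colour, its levels do not decrease, and its successive
differences are extreme weights of summands of $V$. If
$\lambda=\lambda'+\omega_i\in\Lambda$ with $\lambda'$ dominant, translating the
chain by $\lambda'$ joins $\lambda'$ to $\lambda$ inside $\Lambda$. Conclude by
induction.
\end{proof}

\subsection{Integral models}
Let $\cA$ be a complex semisimple braided tensor category with labels $\Lambda$.
Put $E_\cA(\lambda,\mu)=0$ if one of the two labels is not in $\Lambda$.

\begin{defn}\label{model}
A \emph{model} with fibre $\cA$ consists of graded lattices
$E(\lambda,\mu)\subset\E(\lambda,\mu)$ for $\lambda,\mu\in\Lb$, of lattices
$S(\lambda,\mu)\subset\E^2(\lambda,\mu)$ for $\lambda,\mu\in\Lambda$, and of maps
\[
\pi:E(\lambda,\mu)\to E_\cA(\lambda,\mu),\qquad
\pi:S(\lambda,\mu)\to E^2_\cA(\lambda,\mu).
\]
These maps are $\cO$-linear, with $t$ acting as zero on the targets, and the
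first preserves colours. For $\lambda,\mu\in\Lambda$ we require the following.
\begin{itemize}
\item[(M1)] The map $E(\lambda,\mu)/tE(\lambda,\mu)\to E_\cA(\lambda,\mu)$ is
onto. Its kernel is one-dimensional if $\lambda=\mu$ is critical, and zero
otherwise.
\item[(M2)] The intersection of $S(\lambda,\mu)$ with the sum of the channels in
$\Lb$ is
\[
S_0(\lambda,\mu)=\bigoplus_{\eta\in\Lb}E(\lambda,\eta)\otimes E(\eta,\mu),
\]
and on it $\pi(u\otimes v)=\pi(u)\otimes\pi(v)$.
\item[(M3)] The operator $b$ preserves $S(\lambda,\mu)$, and $\pi b=b_\cA\pi$.
\end{itemize}
If $\g=E_8$ we require two more properties.
\begin{itemize}
\item[(M4)] The operator $D=1_V\otimes c_{V_\lambda,V}c_{V,V_\lambda}$ preserves
$S(\lambda,\lambda)$.
\item[(M5)] There are morphisms $\gamma:1\to V\otimes V$ and
$\varepsilon:V\otimes V\to1$ in $\cG$ with
$(\varepsilon\otimes1)(1\otimes\gamma)=1_V$, and morphisms
$\bar\gamma,\bar\varepsilon$ in $\cA$ satisfying the same identity, such that for
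all $\lambda\in\Lambda$:
\begin{itemize}
\item[--] $\gamma\otimes1_\lambda\in S(\lambda,\lambda)$ and
$\pi(\gamma\otimes1_\lambda)=\bar\gamma\otimes1_\lambda$;
\item[--] for $s\in S(\lambda,\lambda)$, the scalar $(\varepsilon\otimes1)s$ lies
in $\cO$ and has value $(\bar\varepsilon\otimes1)\pi(s)$ at $\hbar_0$.
\end{itemize}
\end{itemize}
\end{defn}

\section{The quantum group model}\label{quantum}

We need the following standard facts; see \cite{A,AP,BK,S} for (Q1) and (Q2).
\begin{itemize}
\item[(Q1)] For $\eta\in\Lb$ the Weyl module $V_\eta$ of $U_q(\g)$ is simple and
tilting. Morphism spaces between tensor products of such modules have the same
dimension as for $\g$.
\item[(Q2)] The $V_\lambda$ with $\lambda\in\Lambda$ are the simple objects of
$\cC(\g,q,\ell)$, and those of level $k+1$ become zero. The multiplicity of
$V_\mu$ in a fusion product is $\sum_w\operatorname{sgn}(w)\,m_{w\cdot\mu}$. Here
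$m_\eta$ is the multiplicity in the classical tensor product, and $w$ runs over
the affine Weyl group generated by the Weyl group and the reflection $s_0$ in the
hyperplane $(x+\rho,\theta)=\kappa$, acting by the dot action.
\item[(Q3)] $\cC(\g,q,\ell)$ is a modular category with twist
$e^{2\pi ih_\lambda}$ on $V_\lambda$ \cite{BK,S}. It is unitary, with unitary
braiding \cite{W,X}.
\end{itemize}

\begin{prop}\label{quantum-model}
There is a model with fibre $\cC(\g,q,\ell)$, and $V$ generates this category.
\end{prop}

\begin{proof}
Let $V_\lambda^\cO$ be the Weyl modules of Lusztig's form over $\cO$, and put
\[
E(\lambda,\mu)=\Hom(V_\mu^\cO,V^\cO\otimes V_\lambda^\cO),\qquad
S(\lambda,\mu)=\Hom(V_\mu^\cO,V^\cO\otimes V^\cO\otimes V_\lambda^\cO).
\]
Let $\pi$ be reduction modulo $t$ followed by the quotient functor.

By (Q1), $E/tE$ is the full space of morphisms of $U_q(\g)$-modules, so $\pi$ is
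onto. For $\lambda\in\Lambda$, the constituents of $V\otimes V_\lambda$ lie in
$\Lb$, except $\lambda+\theta$ when $\lambda$ is critical. That constituent
occurs once and equals $s_0\cdot\lambda$. Distinct elements of $\Lb$ are not
conjugate under the affine Weyl group, so (Q2) gives (M1).

The evaluation map
\[
\bigoplus_{\eta\in\Lb}E(\lambda,\eta)\otimes V_\eta^\cO\longrightarrow
V^\cO\otimes V_\lambda^\cO
\]
is injective modulo $t$, because the $V_\eta$ reduce to pairwise nonisomorphic
simple modules. Its cokernel is therefore torsion free. Tensoring with $V^\cO$
and applying $\Hom(V_\mu^\cO,-)$ gives the first assertion of (M2). The second
holds because $\pi$ comes from a tensor functor that kills the modules of level
$k+1$.

The braiding is defined over $\cO$, which gives (M3) and (M4). For $E_8$, the
module $V^\cO$ is simple modulo $t$ and hence self-dual, which gives (M5).
Finally $V$ generates, by (M1) and Lemma~\ref{graph}(b).
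\end{proof}

\section{The KZ equation and the Huang--Lepowsky model}\label{kz}

\subsection{The Huang--Lepowsky structure}
We use the following description of the semisimple braided tensor category
$\RHL$; see \cite{FZ,HL,M}. Abbreviate $V_{\lambda_i}$, $L_{\lambda_i}$,
$h_{\lambda_i}$ to $V_i$, $L_i$, $h_i$.
\begin{itemize}
\item[(H1)] Morphisms $F:L_1\boxtimes L_2\to L_\nu$ correspond to intertwining
operators $\cY$. For $v_i\in V_i$ the top component of $\cY(v_1,x)v_2$ is
$x^{h_\nu-h_1-h_2}\varphi_F(v_1\otimes v_2)$. The map from $F$ to its
\emph{initial term} $\varphi_F\in\Hom_\g(V_1\otimes V_2,V_\nu)$ is injective. Its
image consists of the maps that vanish on
$e_\theta^{\,k+1-\lev\lambda_2}V_1\otimes v_{\lambda_2}$, where $v_{\lambda_2}$
is a highest weight vector \cite[Theorem 3.2.3]{FZ}.
\item[(H2)] If $F$ corresponds to $\cY$, then $Fc^{\pm1}$ corresponds to
$e^{xL_{-1}}\cY(v_2,e^{\pm\pi i}x)v_1$. In particular
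$\varphi_{Fc}=\varphi_F\Sigma e^{\pi i\Omega/\kappa}$. The initial terms of the
unit constraints are identities, and the twist is $e^{2\pi iL_0}$.
\item[(H3)] A morphism $F:L_1\boxtimes L_2\boxtimes L_3\to L_\nu$ is represented
in one bracketing by a sum of products $\cY_1(v_1,z_1)\cY_2(v_2,z_2)v_3$, and in
the other by a sum of iterates $\cY^1(\cY^2(v_1,z_1-z_2)v_2,z_2)v_3$. The two
sums converge and agree for $z_1>z_2>z_1-z_2>0$. For $v_i\in V_i$ their top
component is a function $f_F(z_1,z_2)$ with values in
$\Hom_\g(V_1\otimes V_2\otimes V_3,V_\nu)$. It satisfies the KZ equations
$df_F=\hbar_0f_F\varpi$, where
\[
\varpi=\Omega_{12}\,d\log(z_1-z_2)+\Omega_{13}\,d\log z_1+\Omega_{23}\,d\log z_2 .
\]
\end{itemize}

\subsection{Pairing with the adjoint equation}
For $u\in\Hom_\g(V_\nu,V_1\otimes V_2)\otimes\cO$ define
$\pi(u)\in\Hom(L_\nu,L_1\boxtimes L_2)$ by
\[
F\,\pi(u)=\varphi_F\,u(\hbar_0)\qquad\text{for all }F:L_1\boxtimes L_2\to L_\nu .
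\]
This map is onto by (H1). Put $\pi(u)=0$ if one of the weights is not in
$\Lambda$.

Now let $\lambda_1,\lambda_2,\lambda_3,\nu\in\Lambda$. Let $\Sol$ be the
$\cO$-module of solutions of \eqref{adjoint} with $s(\frac12)\in H\otimes\cO$.
These are the solutions holomorphic in $\hbar$ at $\hbar_0$. Equation
\eqref{adjoint} is the restriction of $ds=-\hbar\varpi s$ to $z_1=1$,
$z_2=1-x$. Since $\Omega_{12}+\Omega_{13}+\Omega_{23}$ is scalar on $H$, each $s$
extends by homogeneity to a solution in two variables. At $\hbar=\hbar_0$ the
product $f_Fs$ is constant, so we can define
\[
\pi:\Sol\to\Hom(L_\nu,L_1\boxtimes L_2\boxtimes L_3),\qquad
F\,\pi(s)=f_F\,s|_{\hbar=\hbar_0}.
\]

Write $H=\bigoplus_\eta H_\eta$ according to the isotypic components of
$V_1\otimes V_2$. We again call the summands channels.

\begin{lemma}\label{frobenius}
We have
\[
\Sol\cap\Psi_0\Big(\bigoplus_{\eta\in\Lb}H_\eta\otimes K\Big)
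=\Psi_0\Big(\bigoplus_{\eta\in\Lb}H_\eta\otimes\cO\Big).
\]
Moreover, for $\eta\in\Lb$, $u\in\Hom_\g(V_\eta,V_1\otimes V_2)$ and
$v\in\Hom_\g(V_\nu,V_\eta\otimes V_3)$,
\[
\pi\big(\Psi_0(u\otimes1)v\big)=(\pi(u)\boxtimes1)\,\pi(v).
\]
The same statements hold for $\Psi_1$ and the isotypic components of
$V_2\otimes V_3$.
\end{lemma}

\begin{proof}
Say that $\zeta$ is \emph{within $n$ of} $\eta$ if $\delta=\zeta-\eta$ is a sum
of at most $n$ roots. For $\eta\in\Lb$ and any root $\beta$ we have
$|(\eta+\rho,\beta)|\le(\eta+\rho,\theta)\le\kappa$. Hence, if $n\ge1$ and
$\zeta$ is within $n$ of $\eta$,
\begin{equation}\label{casimir}
C_\zeta-C_\eta=2(\eta+\rho,\delta)+(\delta,\delta)>-2n\kappa .
\end{equation}

Let $a$ be the eigenvalue of $\Omega_{12}$ on $H_\eta$, and let $s_0\in H_\eta$.
The series $s=x^{-\hbar a}\sum_ns_nx^n$ solves \eqref{adjoint} if and only if
\[
\big(n+\hbar(\Omega_{12}-a)\big)s_n=\hbar\,\Omega_{23}(s_0+\dots+s_{n-1}).
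\]
The action of $\g$ on the second factor is a $\g$-map
$\g\otimes(V_1\otimes V_2)\to V_1\otimes V_2$. So $\Omega_{23}$ takes each
channel into the channels within $1$ of it, and we may look for $s_n$ in the
channels within $n$ of $\eta$. On such a channel $\zeta$ the operator on the left
is the scalar $n+\hbar(C_\zeta-C_\eta)/2$. By \eqref{casimir} it is positive at
$\hbar_0$.

There are finitely many channels, so these scalars are bounded below in modulus
by a constant times $n$ on a fixed neighbourhood of $\hbar_0$. There the $s_n$
are holomorphic and grow at most polynomially in $n$. Thus the series converges,
and $\Psi_0s_0=s$ lies in $\Sol$.

A nontrivial linear combination of these series does not vanish at $\hbar_0$, as
one sees from the lowest power of $x$ that occurs in it. This proves the first
assertion.

For the second, let $F=F^1(F^2\boxtimes1)$ factor through
$L_\zeta\boxtimes L_3$. Expanding the iterate in (H3) gives
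\[
f_F(1,1-x)=x^{h_\zeta-h_1-h_2}\sum_nf_nx^n,\qquad
f_0=\varphi_{F^1}(\varphi_{F^2}\otimes1).
\]
The subspace of degree $m$ of $L_\zeta$ is a quotient of a sum of modules
$\g^{\otimes j}\otimes V_\zeta$ with $j\le m$. So $f_n$ vanishes outside the
channels within $n$ of $\zeta$. At $\hbar_0$ we obtain
\[
f_Fs=x^{h_\zeta-h_\eta}\sum_{n,m}f_ns_m\,x^{n+m}.
\]
This function is constant, so only the terms with $n+m=h_\eta-h_\zeta$ count. If
such a term is nonzero, then $\zeta$ is within $n+m$ of $\eta$ and
$C_\zeta-C_\eta=-2(n+m)\kappa$. By \eqref{casimir} this forces $n+m=0$. Hence
$f_Fs=f_0s_0$. For $s_0=(u\otimes1)v$ this is
$(\varphi_{F^1}v)(\varphi_{F^2}u)$ if $\zeta=\eta$, and zero otherwise, as
required.

At $x=1$ the argument is the same, with products in place of iterates.
\end{proof}

\subsection{The model}

\begin{prop}\label{affine-model}
There is a model with fibre $\RHL$.
\end{prop}

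\begin{proof}
Put $E(\lambda,\mu)=\Hom_\g(V_\mu,V\otimes V_\lambda)\otimes\cO$. Let
$S(\lambda,\mu)=\Psi_1^{-1}(\Sol)$, formed for the triple $(V,V,V_\lambda)$ and
$\nu=\mu$. The maps $\pi$ are those defined above.

\emph{(M1).} Let $v\in V$ have weight $\beta$. The vector
$e_\theta^{\,k+1-\lev\lambda}v\otimes v_\lambda$ has level
$\lev\beta+2k+2-\lev\lambda$. All weights of $V_\mu$ have level at most $k$. So
the condition in (H1) is empty unless $\lambda$ is critical and $\beta=-\theta$.
In that case it reads $\varphi(h_\theta\otimes v_\lambda)=0$, where $h_\theta$ is
the coroot of $\theta$.

Each simple root vector $e_i$ takes $h_\theta\otimes v_\lambda$ to zero or to a
vector of level $k+1$. So $\varphi(h_\theta\otimes v_\lambda)$ is a singular
vector of weight $\lambda$ in $V_\mu$, and it vanishes if $\mu\ne\lambda$. For
$\mu=\lambda$ we get a single linear condition. It is nontrivial, since the
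action map $\g\otimes V_\lambda\to V_\lambda$ sends $h_\theta\otimes v_\lambda$
to $kv_\lambda$. Dualizing gives (M1).

\emph{(M2)} is Lemma~\ref{frobenius} for $\Psi_1$.

\emph{(M3).} Continue functions of $(z_1,z_2)$ analytically to $(z_2,z_1)$, along
the half-turn in which $z_1-z_2$ rotates by $-\pi$. Put
\[
\tau s=\Sigma_{12}\,s(z_2,z_1),\qquad \tau f=f(z_2,z_1)\,\Sigma_{12}.
\]
Analytic continuation preserves holomorphy in $\hbar$, so $\tau$ preserves
$\Sol$. Comparing leading terms at $z_1=z_2$ gives
$\tau\Psi_0=\Psi_0(c\otimes1)$, so $\tau$ corresponds to $b$. Substituting (H2)
in the iterate gives $\tau f_F=f_{F(c\boxtimes1)^{-1}}$. Since
$(\tau f_F)(\tau s)=f_Fs$, we get $\pi(\tau s)=(c\boxtimes1)\pi(s)$.

\emph{(M4).} The operator $D$ is a monodromy of \eqref{adjoint} around $x=1$.

\emph{(M5).} Let $\gamma$ be a nonzero constant invariant vector of $V\otimes V$,
and put $\bar\gamma=\pi(\gamma)$, which is nonzero by (M1).
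Lemma~\ref{frobenius} for $\Psi_0$ and $\eta=0$ gives the assertion on
$\gamma\otimes1_\lambda$.

Let $\varepsilon$ be determined by $(\varepsilon\otimes1)(1\otimes\gamma)=1$ in
$\cG$. By Proposition~\ref{meromorphic}, $\varepsilon\gamma$ is, up to sign, the
quantum dimension of $V$. This is a unit of $\cO$, because $\theta\in\Lambda$.
Define $\bar\varepsilon$ by
$\bar\varepsilon\bar\gamma=(\varepsilon\gamma)(\hbar_0)$.

Let $e=(\varepsilon\gamma)^{-1}\gamma\varepsilon\otimes1_\lambda$ be the
projection defined by the trivial summand of $V\otimes V$, and let $\bar e$ be
its analogue in $\RHL$. We claim that $e$ preserves $S(\lambda,\lambda)$ and that
$\pi e=\bar e\pi$. The constituents of $V\otimes V$ have level at most $4$, so
for $k\ge3$ the claim follows from Lemma~\ref{frobenius} for $\Psi_0$. Let $k=2$,
so that $\kappa=32$. The five constituents $\zeta$ have
$C_\zeta/2=0,30,48,60,62$, and only the first number is divisible by $\kappa$.
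The eigenvalue $e^{\pi i\hbar(C_\zeta-2C_\theta)}$ of $b^2$ for $\zeta=0$
therefore differs modulo $t$ from the others. So $e$ is a polynomial in $b^2$
over $\cO$, and the claim follows from (M3) and (H2).

Since $\pi(\gamma\otimes1_\lambda)\ne0$, the claim gives the assertion on
$\varepsilon\otimes1$. Applying that assertion to
$s=1_V\otimes\gamma\in S(\theta,\theta)$, and using (M2), gives
$(\bar\varepsilon\boxtimes1)(1\boxtimes\bar\gamma)=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Truncation to the alcove}
The two models can be cut down to the alcove in the same way.

\begin{prop}\label{truncation}
Given two models, there are graded subspaces
$\E_\flat(\lambda,\mu)\subset\E(\lambda,\mu)$, for $\lambda,\mu\in\Lambda$, and
projections
\[
p:\E^2(\lambda,\mu)\longrightarrow\E_\flat^2(\lambda,\mu)
=\bigoplus_{\eta\in\Lambda}\E_\flat(\lambda,\eta)\otimes\E_\flat(\eta,\mu)
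\]
preserving colours, with the following properties. For either model, with fibre
$\cA$ and with $E_\flat=E\cap\E_\flat$:
\begin{itemize}
\item[(i)] $\pi$ induces an isomorphism $E_\flat/tE_\flat\to E_\cA$;
\item[(ii)] $p(S)\subset E_\flat^2$, and $\pi p=\pi$ on $S$.
\end{itemize}
\end{prop}

If $\g\ne E_8$, take $\E_\flat=\E$ and let $p$ discard the channels outside
$\Lambda$. Then (i) is (M1). By Lemma~\ref{graph}(a) we have $S=S_0$, so (ii)
follows from (M2). We treat $E_8$ in Subsection~\ref{e8}.

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition~\ref{truncation} to the models of
Propositions~\ref{quantum-model} and~\ref{affine-model}. Let $b_\flat$ be the
restriction of $pb$ to $\E_\flat^2$. For either model, (M2), (M3) and (ii) show
that $b_\flat$ preserves $E_\flat^2$ and that $\pi b_\flat=\pi b=b_\cA\pi$ there.
So the connection $(\E_\flat,b_\flat)$ has two invariant lattices. By (i) they
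reduce to the connections of $\cC(\g,q,\ell)$ and of $\RHL$.

The first category is unitary and generated by $V$. By
Theorem~\ref{specialization} the two connections are isomorphic. By
Theorem~\ref{reconstruction} the categories are braided tensor equivalent, with
$L_\lambda$ corresponding to $V_\lambda$. On both objects the twist is
$e^{2\pi ih_\lambda}$. Rigidity, modularity and unitarity now pass to $\RHL$ from
(Q3).
\end{proof}

\subsection{The case of $E_8$}\label{e8}
For critical $\lambda$ each model discards one line in $E(\lambda,\lambda)/t$. We
show that both lines can be lifted to the same line over $K$.

Consider first any semisimple tensor category with morphisms $\gamma,\varepsilon$
such that $(\varepsilon\otimes1)(1\otimes\gamma)=1_V$. For edges
$v\in E(\eta,\lambda)$ and $u\in E(\lambda,\eta)$ put
$B(v,u)=(\varepsilon\otimes1_\eta)(1\otimes v)u$. Choose bases $(u_i)$ of the
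spaces $E(\lambda,\eta)$. Let $p_i:V\otimes X_\lambda\to X_\eta$ be the dual
morphisms, and put $v_i=(1\otimes p_i)(\gamma\otimes1_\lambda)$. Then
\begin{equation}\label{dual-bases}
B(v_i,u_j)=p_iu_j=\delta_{ij},\qquad
\gamma\otimes1_\lambda=\sum_\eta\sum_iu_i\otimes v_i .
\end{equation}
Interchanging $\lambda$ and $\eta$, we see that the pairings $B$ are perfect.

In $\cG$ the form $B$ on $\E(\lambda,\lambda)$ is symmetric. Indeed $\cG$ is
ribbon, $\dim_{\mathbf q}(V_\lambda)B(v,u)$ is the value of the theta graph with
vertices $v$ and $u$, and the adjoint representation is symmetrically self-dual.

In a model, (M2) and (M5) show that $B$ is $\cO$-valued on edges between elements
of $\Lambda$, and that it reduces to $B_\cA(\pi v,\pi u)$. By (M1) it is
therefore unimodular, except on $E(\lambda,\lambda)$ for critical $\lambda$.
There its radical modulo $t$ is the one-dimensional kernel of $\pi$.

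\begin{lemma}\label{critical}
In any model, if $\lambda$ is critical, then $E(\lambda,\lambda)$ has an
orthogonal basis whose vectors have norms $1,\dots,1,t$. Moreover
\[
S(\lambda,\lambda)=S_0(\lambda,\lambda)\oplus\cO\,(\gamma\otimes1_\lambda).
\]
\end{lemma}

\begin{proof}
Units of $\cO$ are squares, so there is an orthogonal basis with norms
$1,\dots,1,t^a$ for some $a\ge1$. Let $\Pi$ be the projection of
$\E^2(\lambda,\lambda)$ onto the channel $\lambda$. By \eqref{dual-bases},
$\Pi(\gamma\otimes1_\lambda)$ has a pole of order exactly $a$ with respect to
$S_0$.

The other channels are of the form $\lambda+\beta$ with $\beta$ a root. The
eigenvalue of $D$ on such a channel, divided by its eigenvalue on the channel
$\lambda$, is $e^{2\pi i\hbar m}$ with $m=(\lambda+\rho,\beta)+1$. Since
$(\lambda+\rho,\theta)=\kappa-1$, we have $-\kappa<m\le\kappa$, with $m=\kappa$
only for $\beta=\theta$. Also $m\ne0$. Otherwise $\beta=-\alpha_i$ with
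$(\lambda,\alpha_i)=0$, and $\lambda+\beta$ would not be dominant. So the ratio
differs from $1$ by a unit if $\beta\ne\theta$, and by a unit times $t$ if
$\beta=\theta$.

By Lagrange interpolation, $t\Pi$ is a polynomial in $D$ over $\cO$. By (M4) and
(M2) it maps $S$ into $S_0$. Hence $a=1$.

By (M2) and Lemma~\ref{graph}(a), the module $S/S_0$ is free of rank one. The
projection $\Pi$ maps $S_0+tS$ into $S_0$, so $\gamma\otimes1_\lambda$ is not in
$S_0+tS$. It therefore generates $S/S_0$.
\end{proof}

The next lemma is the reason for working over $K$ and not over a ramified
extension of it.

\begin{lemma}\label{line}
Let $E$ and $E'$ be lattices in a $K$-space with a symmetric form $B$. Suppose
that each has an orthogonal basis with norms $1,\dots,1,t$. Then there is a
vector $n\in E\cap E'$ such that $B(n,n)$ has valuation $1$ and
$B(n,E+E')\subset t\cO$.
\end{lemma}

\begin{proof}
For a lattice $M$ let $M^\vee$ be the dual lattice, and let $\nu(M)$ be the
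valuation of its Gram determinant. Then
\[
\nu(M^\vee)=-\nu(M),\qquad \nu(E+E')+\nu(E\cap E')=\nu(E)+\nu(E')=2 .
\]
Hence $\nu((E+E')^\vee)=\nu(E\cap E')-2$. Passing to a sublattice cannot decrease
$\nu$, so some $x\in(E+E')^\vee=E^\vee\cap E'^\vee$ lies outside $E\cap E'$. Say
$x\notin E$. The orthogonal basis of $E$ shows that $B(x,x)$ has valuation $-1$.
Since $tE^\vee\subset E$ and $tE'^\vee\subset E'$, we can take $n=tx$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{truncation} for $E_8$]
The morphisms $\varepsilon$ of the two models are proportional, so their pairings
satisfy $B'=sB$ for one scalar $s\in K^\times$. The space $\E(\theta,\theta)$ is
one-dimensional. In both models a generator of its lattice has norm of the same
valuation, namely $0$ if $k\ge3$ and $1$ if $k=2$. So $s$ has even valuation, and
$s=r^2$ with $r\in K^\times$.

For critical $\lambda$, Lemma~\ref{critical} allows us to apply Lemma~\ref{line}
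to $E(\lambda,\lambda)$, $rE'(\lambda,\lambda)$ and the form $B$. Let
$\E_\flat(\lambda,\lambda)$ be the orthogonal complement of the resulting vector
$n$. For all other pairs of labels put $\E_\flat=\E$. Let $p$ discard the
channels outside $\Lambda$, and apply the orthogonal projection onto $\E_\flat$
to each edge of the remaining paths.

In the first model $E(\lambda,\lambda)=E_\flat(\lambda,\lambda)\oplus\cO n$, and
$n$ spans the radical modulo $t$, which is the kernel of $\pi$. The same holds in
the second model with $n/r$ in place of $n$. This proves (i), and with (M2) it
proves (ii) on $S_0$.

By Lemma~\ref{graph}(a) and Lemma~\ref{critical}, it remains to check (ii) on
$\gamma\otimes1_\lambda$ for critical $\lambda$. By \eqref{dual-bases},
\[
p(\gamma\otimes1_\lambda)=\sum_{\eta\in\Lambda}\sum_iu_i\otimes v_i,
\]
where $(u_i)$ is a basis of $E_\flat(\lambda,\eta)$ and $(v_i)$ is the $B$-dual
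basis of $\E_\flat(\eta,\lambda)$. The pairing is unimodular on the lattices
$E_\flat$, so the $v_i$ lie in $E_\flat(\eta,\lambda)$. The vectors $\pi(u_i)$
and $\pi(v_i)$ are dual bases for $B_\cA$. By \eqref{dual-bases} in $\cA$, the
sum therefore reduces to
$\bar\gamma\otimes1_\lambda=\pi(\gamma\otimes1_\lambda)$.
\end{proof}

\section{The Zhu algebra as a unitary coboundary weak quasi-Hopf algebra}
\label{zhu-section}

\subsection{Tannakian reconstruction}
Let $Z$ be a faithful functor from a ribbon fusion category to vector spaces,
with $Z(1)=\C$ and $\dim Z(X)=\dim Z(X^*)$. A \emph{weak quasi-tensor structure}
on $Z$ is a pair of natural maps
\[
F:Z(X)\otimes Z(Y)\to Z(X\otimes Y),\qquad G:Z(X\otimes Y)\to Z(X)\otimes Z(Y),
\]
such that $FG=1$, and which are identities when $X$ or $Y$ is the unit. By
\cite{HO}, the algebra of natural endomorphisms of $Z$ is then a ribbon weak
quasi-Hopf algebra with
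\begin{equation}\label{tannaka}
\Delta(a)=GaF,\qquad \Phi=(1\otimes G)G\,Z(\alpha)\,F(F\otimes1),\qquad
\Sigma R=G\,Z(c)\,F,
\end{equation}
where $\alpha$ is the associator. The functor $Z$ lifts to a ribbon equivalence
onto the representation category of this algebra. By \eqref{tannaka}, a second
structure $(F',G')$ on $Z$ gives the twist of the first algebra by $T=G'F$, whose
partial inverse is $GF'$.

Following \cite{CGP}, a ribbon weak quasi-Hopf algebra with a $C^*$-involution is
\emph{compatible unitary coboundary} if two conditions hold. First, its ribbon
element has a central unitary square root $w$, of counit $1$ and fixed by the
antipode. Second, with inverses understood as partial inverses,
\begin{equation}\label{coboundary}
\Delta(a)^*=\Delta^{\rm op}(a^*),\quad \Phi^*=\Phi_{321},\quad
R^*=R_{21}^{-1},\quad \overline R:=R\,(w\otimes w)^{-1}\Delta(w)\ge0 .
\end{equation}

To define $A_W$, identify $\cC(\g,q,\ell)$ with the category of direct sums of
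the $U_q(\g)$-modules $V_\lambda$, $\lambda\in\Lambda$. There are no nonzero
negligible morphisms between such sums. Let $W$ be the forgetful functor. Split
each $V_\lambda\otimes V_\mu$ into a module of this kind and a negligible module,
and let $F_W$ and $G_W$ be the projection onto the first summand and its
inclusion. They are mutually inverse modulo negligible morphisms. So the
associator of the category is $F_W(1\otimes F_W)(G_W\otimes1)G_W$, and its
inverse is given by the mirror formula. With $P_W=G_WF_W$, \eqref{tannaka}
becomes
\[
\Phi_W=(1\otimes\Delta)(P_W)\,(\Delta\otimes1)(P_W),\qquad
\Phi_W^{-1}=(\Delta\otimes1)(P_W)\,(1\otimes\Delta)(P_W).
\]
This is the form of the associator that defines a weak Hopf algebra in
\cite{CGP}. The resulting algebra is $A_W$. A different choice of splittings
changes it by a twist.

\subsection{Proof of Theorem \ref{zhu}}
Part (a) follows from Theorem~\ref{main} by transport of structure.

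For (b), give $\RHL$ the unitary structure provided by Theorem~\ref{main}. Give
each $V_\lambda$ an inner product invariant under the compact real form of $\g$.
Then $Z(X)=\bigoplus_\lambda\Hom(L_\lambda,X)\otimes V_\lambda$ is a Hilbert
space, and $Z$ is a $*$-functor whose algebra of endomorphisms is $A$.

Let $I_{\lambda\mu}:V_\lambda\otimes V_\mu\to Z(L_\lambda\boxtimes L_\mu)$ be the
initial term of the universal intertwining operator. It is a $\g$-map, and it is
onto by (H1). Put
\[
F=(II^*)^{-1/2}I,\qquad G=F^*,\qquad P=GF,
\]
and extend these maps to all objects by naturality. This is a weak quasi-tensor
structure. The tensor product of $V_\lambda$ and $V_\mu$ that it defines is the
quotient of $V_\lambda\otimes V_\mu$ by $\ker I_{\lambda\mu}$, as in
$\Rep_{\rm HL}(A)$.

By (H2) we have
$Z(c)I_{\lambda\mu}=I_{\mu\lambda}\Sigma e^{\pi i\Omega/\kappa}$. Both $Z(c)$ and
$\Sigma e^{\pi i\Omega/\kappa}$ are unitary, so the same identity holds with $F$
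in place of $I$. Let $w$ act on $V_\lambda$ by $e^{-\pi ih_\lambda}$. It is a
central unitary square root of the ribbon element, and it is fixed by the
antipode because $h_\lambda=h_{\lambda^*}$. From \eqref{tannaka} we obtain
\[
P_{21}=P,\qquad R=e^{\pi i\Omega/\kappa}P=(w\otimes w)\Delta(w^{-1}),\qquad
\overline R=P .
\]
In particular $R_{21}=R$ and $R^*=R^{-1}$.

In any quasitriangular weak quasi-bialgebra the twist by $R$ gives the
co-opposite structure $(\Delta^{\rm op},\Phi_{321}^{-1})$. Here $R$ is the
coboundary of a central element, so twisting by it changes nothing. Thus
$\Delta^{\rm op}=\Delta$ and $\Phi_{321}^{-1}=\Phi$. Since $G=F^*$ and $\alpha$
is unitary, $\Delta$ preserves the involution and $\Phi^*=\Phi^{-1}$. This proves
\eqref{coboundary}.

Under the equivalence of Theorem~\ref{main}, the functors $Z$ and $W$ take each
simple object to spaces of the same dimension. So they are isomorphic as linear
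functors. Choosing an isomorphism identifies $A$ with the twist of $A_W$ by
$GF_W$. This proves (b).

For (c), untwisting and Tannakian reconstruction give ribbon equivalences
$\Rep_T(A)\to\Rep(A_W)\to\cC(\g,q,\ell)$ that preserve highest weights. By
Theorem~\ref{main} there is therefore a ribbon equivalence $\RHL\to\Rep_T(A)$
taking $L_\lambda$ to $V_\lambda$. It agrees with $Z$ on simple objects, so it is
naturally isomorphic to $Z$. Transporting its tensor structure to $Z$ completes
the proof. \qed

\begin{rem}
One may also use the initial term $I$ itself in place of $F$, together with any
equivariant right inverse. This gives another twist $T$ of $A_W$. For it the
tensor structure of $Z$ in (c) is the one given by initial terms, and
$\Rep_T(A)$ is identified with $\Rep_{\rm HL}(A)$ with no rescaling.
\end{rem}

\end{document}
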